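\documentclass[aps,prl,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\ev}{^{\rm e}}
\newcommand{\od}{^{\rm o}}

\begin{document}

\title{Drift of a Small Neutrally Buoyant Sphere in a Navier--Stokes Fluid\\
and Targeting of KAM Islands}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove from the Navier--Stokes equations that, in a cellular flow at small Reynolds number, a neutrally buoyant sphere of arbitrarily small Stokes number leaves the vortices and ends at the separatrices. In time-periodic flows an explicit flux decides which KAM islands capture the sphere and which expel it, and any given island can be made a trap.
\end{abstract}

\maketitle

We prove that a small rigid sphere with the density of the surrounding fluid can end far from the streamline on which it was released, however small its Stokes number. Babiano, Cartwright, Piro, and Provenzale \cite{babiano} found from a truncated force law that such a sphere detaches from the flow where the stretching rate exceeds its relaxation rate. They observed numerically that it then settles in vortex cores and on KAM tori. We dispense with both the force law and the threshold, and treat the coupled equations of fluid and sphere, for all time, at a small fixed Reynolds number. A sphere of radius $a$ has a drift of order $a^3$ that does not preserve volume. In the steady cellular flow of Ref.~\cite{babiano} this drift acts in the sense opposite to that seen above the threshold: it empties the vortices. When the cells oscillate, the sphere is expelled through the large KAM tori and captured by small islands near the separatrices. Finally, in any time-periodic Hamiltonian system on the two-torus, any given KAM island can be made to capture the sphere without changing the Hamiltonian dynamics.

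We work with the exact equations of motion. The fluid fills the torus $\mathbb T=(\mathbb R/2\pi\mathbb Z)^3$ and has unit density and viscosity $1/\eps$, so that $\eps$ is the Reynolds number. The undisturbed velocity $u(t,x)$ is any smooth solenoidal field on $\mathbb R\times\mathbb T$, bounded with all its derivatives. It is sustained by the force $f=\partial_tu+u\cdot\nabla u-\eps^{-1}\Delta u$, which acts per unit mass on fluid and sphere alike. The sphere has unit density, center $X(t)$, and a no-slip surface, and it translates and rotates freely. Its Stokes number is $2\eps a^2/9$.

Put $y=x-X(t)$, $r=|y|$, and $B_a=\{r<a\}$, and let $V(t,y)$ be the velocity of the fluid or solid at $y$. It belongs to the space $\mathcal V$ of solenoidal $H^1$ fields that are rigid motions on $B_a$. With $(\cdot,\cdot)$ and $\|\cdot\|$ the product and norm of $L^2(\mathbb T)$, the equations of Navier--Stokes and Newton together read
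\begin{equation}
\frac{d}{dt}(V,\varphi)+\eps^{-1}(\nabla V,\nabla\varphi)
=\big(V,\partial_t\varphi+(V-\dot X)\cdot\nabla\varphi\big)+(f,\varphi),
\qquad \dot X=V(t,0),
\label{ns}
\end{equation}
for every $\varphi$ that is locally Lipschitz in time with values in $\mathcal V$. By a solution we mean a Leray--Hopf solution. Thus $V$ is weakly continuous in $L^2$, lies in $L^2_{\rm loc}([0,\infty);\mathcal V)$, and obeys the energy inequality from $t=0$ and from almost every later time. Since $\mathcal V$ is independent of time and embeds compactly in $L^2$, the usual Galerkin construction provides such solutions for all time; cf.\ Ref.~\cite{weak}. Our results hold for every solution whose disturbance $w(t,y)=V(t,y)-u(t,X+y)$ satisfies
\begin{equation}
\|w(0)\|\le C_0a^{5/2},\qquad \int w(0)\,dy=0,
\label{data}
\end{equation}
with $C_0$ fixed. This is the case, for example, if a ball of the undisturbed fluid is suddenly frozen, that is, if $V(0)$ is the $L^2$ projection of $u$ on the closure of $\mathcal V$.

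Most work on this problem since Ref.~\cite{babiano} has kept to the equation of Maxey and Riley \cite{maxey}. Sapsis and Haller \cite{sapsis} expressed the threshold through the rate of strain and proved that below it any slip decays. The history force has been restored \cite{memory}, and the targeting scheme has grown into the method of bailout embeddings \cite{bailout}. For the exact equations in the whole space, Bravin and Ne\v casov\'a \cite{bravin} proved by a relative energy estimate that a shrinking body follows a fluid trajectory over a fixed time. The effect we seek takes a time of order $a^{-3}$. Its mechanism is the inertial lift discovered in pipes by Segr\'e and Silberberg \cite{segre} and calculated for ducts by formal expansions \cite{lift}. From that literature we take the use of the reciprocal theorem and the picture of the sphere as a stresslet. A sphere in a cellular flow has been simulated with full resolution \cite{fukada}, and attractors of density-matched spheres in closed vortices have been traced to their interaction with walls \cite{walls}. Our flows have no walls, and we control the error uniformly in time, so that we can prove where the sphere goes.

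To state the drift law we need some notation. Let $J$ be the Jacobian matrix of $u$ at $(t,x)$, let $S$ be its symmetric part, and put
\[
\D=\partial_t+u(t,x)\cdot\nabla_x,\qquad b(t,x,y)=u(t,x+y)-u(t,x).
\]
On functions of $y$, $\nabla$ and $\Delta$ act on $y$. Superscripts e and o denote the even and odd parts in $y$; in particular $b\ev=O(r^2)$. The periodic Stokeslet and stresslet are
\[
G_{ij}(y)=\frac1{(2\pi)^3}\sum_{k\ne0}\Big(\delta_{ij}-\frac{k_ik_j}{|k|^2}\Big)\frac{e^{ik\cdot y}}{|k|^2},
\qquad Z_i=\frac{20\pi}3S_{jk}\partial_kG_{ij}.
\]
Near the origin $G_{ij}=(\delta_{ij}+n_in_j)/(8\pi r)+G^{\rm reg}_{ij}$, where $n=y/r$ and $G^{\rm reg}$ is smooth and even. We define the lift field
\begin{equation}
W(t,x)=\int\mathcal K\,b\ev\,dy,\qquad
\mathcal K_{ij}=(\partial_jG_{ik}+\partial_kG_{ij})Z_k
=\frac5{4\pi}\frac{n_in_j\,(n\cdot Sn)}{r^4}+O(r^{-1}).
\label{W}
\end{equation}
The integral converges absolutely. The field $W$ is smooth and depends only on the instantaneous flow, but on the whole of it.

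Fix any $\alpha\in(0,1)$. The constants in $\lesssim$ and $O$ are independent of $a$, $t$, and the solution, but may depend on $\eps$ and $\alpha$ unless we say otherwise. We write $O_*(a^p)$ for a function of time whose modulus has integral $\lesssim a^p$ over every interval of unit length. The drift law gives the rate of change of an arbitrary observable $I$ along the path of the sphere.

\medskip
(I) {\it Let $\eps\le\eps_0(u)$. For each smooth $I(t,x)$, bounded with its derivatives, there is a matrix field $M(t,x)$, independent of $a$ and linear in $I$, with $\|M\|_{C^2}\le C\|I\|_{C^6}$ uniformly in $\eps$, such that for all small $a$ and all $t\ge0$}
\begin{equation}
\frac d{dt}\big[I(t,X)+\xi(t)\big]
=\D I+\frac{a^2}6\Delta u\cdot\nabla I
+\eps a^3\big(W\cdot\nabla I+\eps\,S:M\big)+O_*(a^{3+\alpha}).
\label{law}
\end{equation}
{\it Here the right side is taken at $(t,X(t))$, and $|\xi|\lesssim a^{5/2}$. The constants depend on $I$ only through $\|I\|_{C^6}$.}
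\medskip

The term $\xi$ does not accumulate in time. The second term on the right is Fax\'en's correction, which is solenoidal, so $W$ is the first velocity that can concentrate particles. We prove (I) in three steps: an energy estimate for the disturbance, the construction of an adjoint flow, and a reciprocal identity between the two.

Let $\eta=\dot X-u(t,X)$ be the slip, take $b$, $J$, and $S$ at $x=X(t)$, and put $\mathcal B\varphi=b\cdot\nabla\varphi-\varphi_j\nabla b_j$. Subtraction of the equation for $u$ from Eq.~(\ref{ns}) gives
\begin{equation}
\frac d{dt}(w,\varphi)+\eps^{-1}(\nabla w,\nabla\varphi)
=\big(w,\partial_t\varphi+\mathcal B\varphi+(w-\eta)\cdot\nabla\varphi\big).
\label{dist}
\end{equation}
Constant test fields show that $w$ keeps zero mean.

We shall make fields rigid on $B_a$ by a device of Feireisl, Roy, and Zarnescu, also used in Ref.~\cite{bravin}. Given a solenoidal $h$ with mean $\bar h$ over $B_{2a}$, cut off $\bar h-h$ between $r=a$ and $r=2a$, and restore incompressibility in that shell with Bogovskii's operator \cite{galdi}. The result $Rh$ is linear in $h$, solenoidal, and supported in $B_{2a}$. By scaling and Poincar\'e's inequality,
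\begin{equation}
h+Rh=\bar h\ \text{ on }B_a,\qquad
\|\nabla Rh\|+a^{-1}\|Rh\|\lesssim\|\nabla h\|_{L^2(B_{2a})}.
\label{R}
\end{equation}
We also need the Stokes disturbance of a sphere in the pure strain $Sy$ \cite{kim}. It equals $-Sy$ in $B_a$ and
\[
-\frac{a^5}{r^5}Sy-\frac52\Big(\frac{a^3}{r^5}-\frac{a^5}{r^7}\Big)(y\cdot Sy)\,y
\]
outside, and the total traction on the sphere is $5Sn$. Cut this field off in the same way between $r=1$ and $r=2$, and call the odd part of the result $\sigma$. Then $|\sigma|\lesssim\min(a,a^3r^{-2})$, $\|\sigma\|\lesssim a^{5/2}$, and $\|\nabla\sigma\|\lesssim a^{3/2}$. For solenoidal $h$, integration by parts gives
\begin{equation}
(\nabla\sigma,\nabla h)=-5\int_{B_a}S:\nabla h\,dy+O\big(a^3\|h\|_{L^2(r>1)}\big).
\label{traction}
\end{equation}

Set $\Sigma=\sigma+R(b-Jy)$ and $z=w-\Sigma$. By Eq.~(\ref{R}) the second part of $\Sigma$ has $H^1$ norm $O(a^{5/2})$. On $B_a$ the field $b+\Sigma$ is a rotation plus a constant of order $a^2$. Hence $z\in\mathcal V$, and its mean over $B_a$ is $\eta+O(a^2)$. Its mean over $\mathbb T$ is zero, because a solenoidal field supported in a ball has zero integral. Sobolev's inequality $\|z\|_6\lesssim\|\nabla z\|$ therefore yields
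\begin{equation}
|\eta|\lesssim a^2+a^{-1/2}\|\nabla z\|.
\label{slip}
\end{equation}
We combine the energy inequality with Eq.~(\ref{ns}) tested against $u(t,X+y)+\Sigma$. The result, in the same integrated sense as the energy inequality, is
\begin{align*}
\frac12\frac d{dt}\|z\|^2+\eps^{-1}\|\nabla z\|^2\le{}&
-\big(z\cdot\nabla(b+\Sigma),z\big)-(\partial_t\Sigma+\Sigma\cdot\nabla b,z)\\
&+\big(\Sigma,(b-\eta+\Sigma)\cdot\nabla z\big)-\eps^{-1}(\nabla\Sigma,\nabla z).
\end{align*}
The first term on the right is at most $(\|\nabla u\|_\infty+Ca^{3/2})\|\nabla z\|^2$. The second and third are $\lesssim(1+|\eta|)a^{5/2}\|\nabla z\|$, since $\|\Sigma\|\lesssim a^{5/2}$, $\|\partial_t\Sigma\|\lesssim(1+|\eta|)a^{5/2}$, and $\|\Sigma\|_4^2\lesssim a^3$. The last is $\lesssim a^{5/2}\|\nabla z\|$ by Eqs.~(\ref{R}) and (\ref{traction}). If $\eps\|\nabla u\|_\infty\le1/2$ and $a$ is small, Eq.~(\ref{slip}) lets us absorb all terms quadratic in $\nabla z$, which leaves
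\[
\frac d{dt}\|z\|^2+\frac1{2\eps}\|\nabla z\|^2\lesssim a^5 .
\]
Since $\|z\|\le\|\nabla z\|$, Gronwall's lemma and Eq.~(\ref{data}) give bounds for all time. In terms of $v=w-\sigma$ and $s(t)=a^{5/2}+\|\nabla v\|$ they are
\begin{equation}
\|w\|\lesssim a^{5/2},\qquad s^2=O_*(a^5),\qquad
|\eta|\lesssim a^{-1/2}s=O_*(a^2),\qquad \|\nabla w\|\lesssim a^{3/2}+s.
\label{energy}
\end{equation}

These bounds locate the velocity of the sphere only to order $a^2$. To gain the next order we correct the Stokeslet so that it solves the adjoint of the linearized equations. Put
\[
e=\nabla_xI,\qquad \mathcal L=\D+\mathcal B,\qquad g=\mathcal L(Ge).
\]
Then $|g|\lesssim r^{-1}$, while $g\od=b\ev\cdot\nabla(Ge)-(Ge)_j\nabla b\ev_j$ is bounded. The same holds for their derivatives in $(t,x)$. With $P$ the projection on solenoidal fields of zero mean, we look for $\chi(t,x,y)=P\chi$ such that
\begin{equation}
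-\Delta\chi=P(g+\eps\mathcal L\chi).
\label{adjoint}
\end{equation}
Let $\Theta_\tau$ be the flow of $\D$ on $\mathbb R\times\mathbb T$. Differentiation along this flow shows that Eq.~(\ref{adjoint}) follows from
\[
\chi=\int_0^\infty e^{\tau\Delta}P(g+\eps\mathcal B\chi)\circ\Theta_{\eps\tau}\,d\tau .
\]
We solve this in $C^4(H^1)$, the space of $H^1$ fields with four bounded continuous derivatives in $(t,x)$. The operator $\mathcal B$ is bounded from $H^1$ to $L^2$. The operator $e^{\tau\Delta}P$ maps $L^2$ to $H^1$ with norm at most $C\tau^{-1/2}e^{-\tau/2}$. Composition with $\Theta_{\eps\tau}$ has norm at most $Ce^{C\eps\tau}$ on $C^4$. For $\eps\le\eps_0(u)$ the right side is thus a contraction, and its unique fixed point is bounded uniformly in $\eps$.

We now apply elliptic regularity to Eq.~(\ref{adjoint}) three times. First, $\chi\in C^3(H^2)$, so that $\D\chi\in C^2(L^\infty)$ and $\mathcal B\chi\in C^2(L^6)$. Second, $\chi\in C^2(W^{2,p})$ for every $p<3$, so that $\nabla\chi$ and $\mathcal L\chi$ lie in $C^2(L^q)$ for every finite $q$. Third, since $P$ preserves parity and $g\od$ is bounded,
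\[
\chi\od=G*g\od+\eps\,G*(\mathcal L\chi)\od ,
\]
where both convolutions lie in $C^2(W^{2,q})$ for every finite $q$, and so in $C^2(C^{1,\alpha})$. All these bounds are uniform in $\eps$. We define $M$ as $-20\pi/3$ times the gradient of the second convolution at $y=0$. For the first, $-(20\pi/3)S:\nabla(G*g\od)(0)=\int Z\cdot g\od\,dy$. One integration by parts turns this into $e\cdot W$, with no contribution from the origin because $b\ev=O(r^2)$. Hence
\begin{equation}
-\frac{20\pi}3\,S:\nabla\chi\od\big|_{y=0}=e\cdot W+\eps\,S:M.
\label{grad}
\end{equation}

For the last step let $G_a$ be the average of the translates of $G$ over $\partial B_a$, and define $G_a^{\rm reg}$ likewise. The same average of the free-space Stokeslet is Stokes's flow around a translating sphere. It equals $\delta_{ij}/(6\pi a)$ in $B_a$, and outside it is obtained by applying $1+a^2\Delta/6$ to the Stokeslet \cite{kim}. Therefore
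\begin{equation}
|\nabla G_a|\lesssim(r+a)^{-2},\qquad
|G_a-G|+r|\nabla(G_a-G)|\lesssim\min(r^{-1},a^2r^{-3}).
\label{Ga}
\end{equation}
Moreover $(\nabla w,\nabla G_ae)$ is the mean of $e\cdot w$ over $\partial B_a$, which is $e\cdot(\eta-a^2\Delta u/6)+O(a^4)$. We test Eq.~(\ref{dist}) against
\[
\varphi=G_ae+\eps\chi+\rho,\qquad \rho=R(G_a^{\rm reg}e+\eps\chi),
\]
taken at $x=X(t)$. This field is constant on $B_a$, and its time derivative is $(\D+\eta\cdot\nabla_x)\varphi$. Equation~(\ref{R}) and the bound on $\nabla\chi$ in $L^q$, with $q=3/(1-\alpha)$, give $\|\nabla\rho\|+a^{-1}\|\rho\|\lesssim a^{1/2+\alpha}$, and the same for the first derivatives of $\rho$ in $(t,x)$. Put $\xi=\eps(w,\varphi)$, so that $|\xi|\lesssim a^{5/2}$. By Eq.~(\ref{adjoint}), $(\nabla w,\nabla\chi)=(w,\mathcal L[Ge+\eps\chi])$, and we are left with
\begin{align}
\dot\xi+e\cdot\Big(\eta-\frac{a^2}6\Delta u\Big)={}&-(\nabla w,\nabla\rho)
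+\eps\big(w,\mathcal L[(G_a-G)e+\rho]\big)\nonumber\\
&+\eps\big(w,\eta\cdot(\nabla_x-\nabla)\varphi\big)+\eps(w,w\cdot\nabla\varphi)+O(a^4).
\label{recip}
\end{align}

We estimate the four products on the right in turn, using $w=\sigma+v$ and Eq.~(\ref{energy}). In the first, $|(\nabla v,\nabla\rho)|\lesssim a^{1/2+\alpha}s=O_*(a^{3+\alpha})$. The gradient of an even field integrates to zero over $B_a$, so Eqs.~(\ref{R}), (\ref{traction}), and (\ref{grad}) give
\[
-(\nabla\sigma,\nabla\rho)=-5\eps\int_{B_a}S:\nabla\chi\od\,dy
=\eps a^3(e\cdot W+\eps\,S:M)+O(a^{3+\alpha}).
\]

In the second, $\|\mathcal L\rho\|\lesssim a^{3/2+\alpha}$ because $|b|\lesssim a$ on $B_{2a}$, so $\rho$ contributes $O(a^4)$. By Eq.~(\ref{Ga}) the field $\mathcal L[(G_a-G)e]$ has $L^{6/5}$ norm $O(a^{3/2})$, so its product with $v$ is $\lesssim a^{3/2}s=O_*(a^4)$. Only its odd part has a nonzero product with $\sigma$. That part contains $b\ev$ and is $\lesssim\min(1,a^2r^{-2})$, so this product is $O(a^4)$.

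The third is $\lesssim|\eta|\,\|w\|\,a^{-1/2}=O_*(a^4)$.

In the fourth, $(\sigma,\sigma\cdot\nabla G_ae)=0$ by parity. By Hardy's inequality the remaining terms with $G_a$ are
\[
\lesssim\int\big(|v|^2+|v||\sigma|\big)r^{-2}\,dy\lesssim s^2+a^{3/2}s .
\]
The term with $\chi$ is $\lesssim\|w\|\,\|w\|_6\|\nabla\chi\|_3$, and that with $\rho$ is $\lesssim a^{1/2}\|w\|_6^2\|\nabla\rho\|$. All of these are $O_*(a^4)$. Since $dI(t,X)/dt=\D I+e\cdot\eta$, Eq.~(\ref{recip}) becomes Eq.~(\ref{law}), and (I) is proved.

To find where the drift leads, we take the cellular flow of Ref.~\cite{babiano}, with its amplitude scaled to one:
\begin{equation}
\psi=\cos(x_1+\mu\sin\omega t)\cos x_2,\qquad u=(\partial_2\psi,-\partial_1\psi,0).
\label{cell}
\end{equation}
Its strain is $S=\gamma\,{\rm diag}(1,-1,0)$, where $\gamma=\sin(x_1+\mu\sin\omega t)\sin x_2$. For this flow the lift turns out to be local:
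\begin{equation}
W=-c\,Su,\qquad c>0.
\label{Su}
\end{equation}
Everything that follows for this flow depends on the sign of $c$, so we compute $c$ exactly.

The flow is a sum of two plane waves. Each has wavevector $q=\sqrt2\,m$ and velocity $U\ell$ at $x$, where $m=(1,\pm1,0)/\sqrt2$ and $\ell=(1,\mp1,0)/\sqrt2$. For either wave $S=\gamma(\ell\otimes m+m\otimes\ell)$, and its part of $b\ev$ is $U(\cos q\cdot y-1)\ell$. Reflection of $y_3$ leaves both of these unchanged, and reflection along $\ell$ reverses both. As $W$ is bilinear in them, the wave contributes a vector parallel to $m$, which we may write as $-cU\gamma m=-cS(U\ell)$. Reflection of $y_2$ shows that $c$ is the same for the two waves.

Integration by parts in Eq.~(\ref{W}) gives $W=-\int G\,(b\ev\cdot\nabla Z+Z\cdot\nabla b\ev)\,dy$. Both factors are in $L^2$, so Parseval's identity applies. Write $k_\ell=k\cdot\ell$ and $k_m=k\cdot m$. The Fourier transform of the stresslet has $m\cdot\hat Z=(20\pi i/3)\gamma k_\ell(|k|^2-2k_m^2)/|k|^4$. Since $k\cdot\hat Z=0$,
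\[
m\cdot\hat G(k+q)\big[k_\ell\hat Z(k)+(q\cdot\hat Z(k))\ell\big]
=k_\ell\,\big(m\cdot\hat Z(k)\big)\frac{|k|^2-|q|^2}{|k+q|^4}.
\]
We sum first along lattice lines parallel to $q$. On each line the three terms of $\cos q\cdot y-1$ give separately convergent series, whose index may be shifted, and $q$ and $-q$ contribute equally. In units of $\sqrt2$ the lattice points are $(k_\ell,k_m,k_3)=(j/2,\,p,\,l/\sqrt2)$, with $j,l\in\mathbb Z$ and $p\in\mathbb Z+j/2$. Put
\[
\kappa^2=\frac{j^2}4+\frac{l^2}2,\qquad D(p)=\kappa^2+p^2,\qquad Y(p)=\frac{\kappa^2-p^2}{D(p)^2}.
\]
Then
\begin{equation}
c=-\frac5{48\pi^2}\sum_{j\ne0,\;l}j^2\sum_pY(p)\Big[\frac{D(p)-1}{D(p+1)^2}-\frac1{D(p)}\Big].
\label{csum}
\end{equation}

The first product in the inner sum has double poles at $\pm i\kappa$ and $-1\pm i\kappa$. Expand it in partial fractions and shift $p$ by one in the fractions of the second pair, which leaves the sum unchanged. It becomes $A_2(p-i\kappa)^{-2}+A_1(p-i\kappa)^{-1}$ plus the complex conjugate, where, with $\zeta=1+2i\kappa$,
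\[
A_2=\frac1{2\zeta^2}+\frac{1+\bar\zeta^{-2}}{4i\kappa},\qquad
A_1=-\frac{\zeta^{-1}+\zeta^{-2}+2\zeta^{-3}}2+\frac{1-\bar\zeta^{-2}+2\bar\zeta^{-3}}{4i\kappa}.
\]
Only the part even in $p$ survives summation. With $\theta=1/(1+4\kappa^2)$ this part is
\[
-2Y\,{\rm Re}\,A_2-\frac{2\kappa}D\,{\rm Im}\,A_1=(\theta-4\theta^2)Y+\frac{\theta-8\theta^2+8\theta^3}D .
\]
Now $\sum_pD^{-1}=\pi T(\tau)/\kappa$, where $\tau=\pi\kappa$, $T=\coth$ for even $j$, and $T=\tanh$ for odd $j$. The other sums follow from $Y=-\partial_\kappa(\kappa/D)$ and $4Y/D=(\partial_\kappa^2+\kappa^{-1}\partial_\kappa)D^{-1}$. We obtain
\begin{equation}
c=\frac5{192\pi}\sum_{j\ne0,\;l}\frac{j^2E}{\kappa^3},\qquad
E=\theta\big[1+8(1-\theta)^2\big]T-\theta(5-4\theta)\,\tau T'+\tau^2T''.
\label{c}
\end{equation}

Every term of this convergent series is positive. For even $j$ this holds because $T>0$, $T'<0$, and $T''>0$. For odd $j$ we have $\tau\ge\pi/2$, $\theta\le1/2$, and
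\[
\frac E{\theta T}=\Big[1+8(1-\theta)^2-(5-4\theta)\frac{2\tau}{\sinh2\tau}\Big]
-\frac{2\tau^2}{\cosh^2\tau}-\frac{8\tau^4}{\pi^2\cosh^2\tau}.
\]
Here $2\tau/\sinh2\tau\le\pi/\sinh\pi<0.28$, so the bracket exceeds $3-3(0.28)=2.16$. The next term decreases for $\tau\ge\pi/2$ and is less than $0.8$. The last is at most $32\tau^4e^{-2\tau}/\pi^2\le512e^{-4}/\pi^2<1$. Thus $E>0$, and Eq.~(\ref{Su}) is proved.

Take first the steady case $\mu=0$. The vortex centers are at $|\psi|=1$ and the separatrices at $\psi=0$. A fluid parcel conserves $\psi$, whereas for the sphere we have the following.

\medskip
(II) {\it There is an absolute constant $\eps_1>0$ such that, for $\eps\le\eps_1$, any $\delta\in(0,1)$, and all sufficiently small $a$, a sphere released with $|\psi(X(0))|\le1-\delta$ obeys}
\begin{equation}
|\psi(X(t))|\le|\psi(X(0))|\,\exp\!\big(-c\,\eps\delta^2a^3t/32\big)+Ca^\alpha
\qquad\text{\it for all }t\ge0.
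\label{expel}
\end{equation}

To prove this we put $I=\psi$ in Eq.~(\ref{law}). The first two terms on the right vanish, as $\Delta u=-2u$, and Eq.~(\ref{Su}) gives
\begin{equation}
W\cdot\nabla\psi=-2c\gamma^2\psi .
\label{out}
\end{equation}
This has the required sign, but it vanishes on the separatrices and on the lines $\gamma=0$, so we must show that the remainder $S:M=\gamma M_0$, where $M_0=M_{11}-M_{22}$, cannot reverse it.

By uniqueness of $\chi$, the map $I\mapsto S:M$ commutes with the symmetries of the flow. Hence $\gamma M_0$ is independent of $t$ and $x_3$, and like $\psi$ it is odd under reflection in each separatrix. A $C^2$ function that vanishes on all these lines is $O(|\psi|)$. Furthermore a quarter turn about a vortex center preserves $u$ and $\psi$ and reverses $\gamma$, so it reverses $M_0$. Thus $M_0$ and its gradient vanish at the center, and $\gamma M_0$ is of fourth order in the distance from it. Together these facts give
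\begin{equation}
|S:M|\le C|\psi|(1-\psi^2)^2,
\label{rem}
\end{equation}
with $C$ independent of $\eps$.

The lines $\gamma=0$ are dealt with by a total derivative. From $\D\gamma=\sin^2x_1-\sin^2x_2$ we find
\[
\D(\gamma\D\gamma)=(\sin^2x_1+\sin^2x_2)^2-4\gamma^2-2\gamma^2(\cos^2x_1+\cos^2x_2)\ge(1-\psi^2)^2-8\gamma^2 .
\]
Where $\psi\ge0$, and for $\eps\le c/(8C)$, it follows that
\[
W\cdot\nabla\psi+\eps\,S:M\le-\frac c8\,\psi(1-\psi^2)^2+\frac c4\,\D(\psi\gamma\D\gamma).
\]
Along the path of the sphere $\D$ differs from $d/dt$ by $\eta\cdot\nabla$, and $\eta=O_*(a^2)$, so the last term may be absorbed into $\xi$ and the error. Put $\lambda=c\eps\delta^2a^3/32$. As long as $0\le\psi\le1-\delta/2$ we then have
\[
\frac d{dt}(\psi+\xi)\le-\lambda(\psi+\xi)+O_*(a^{3+\alpha}),\qquad|\xi|\lesssim a^{5/2},
\]
and likewise for $-\psi$ where $\psi\le0$. Integration from the last zero of $\psi(X)$, or from $t=0$ if there is none, gives Eq.~(\ref{expel}). For small $a$ that bound prevents $|\psi|$ from reaching $1-\delta/2$, so it holds for all time. This proves (II). The time scale $a^{-3}$ cannot be shortened, since Eq.~(\ref{law}) also gives $|\psi(X(t))-\psi(X(0))|\lesssim a^3t+a^{5/2}$.

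In a time-dependent flow there is in general no conserved quantity to use for $I$, but near a KAM torus there is an approximate one. Let $u=(\partial_2H,-\partial_1H,u_3)$, where $H$ and $u_3$ are any smooth periodic functions of $(t,x_1,x_2)$. The motion of fluid parcels in these three periodic variables is Hamiltonian, and $\D$ preserves volume in them. By an island we mean a smooth domain $\mathcal A$ of this extended phase space whose boundary $\Gamma$ is a KAM torus: an invariant two-torus on which the flow is smoothly conjugate to a linear flow with Diophantine frequencies. Its effect on the sphere is decided by the flux of the lift,
\begin{equation}
\Phi=\int_{\mathcal A}\nabla\cdot W\,dt\,dx_1\,dx_2 .
\label{flux}
\end{equation}

(III) {\it Suppose $\Phi<0$, and fix $\beta\in(0,1)$. Let $\eps$ be sufficiently small, and then $a$ sufficiently small. A sphere whose center is within a distance $a^\beta$ of $\mathcal A$ at some time $t_0$ lies inside $\mathcal A$, with its center farther than $a^\beta$ from $\Gamma$, for all $t\ge t_0+Ca^{\beta-3}$. If $\Phi>0$, the same holds with $\mathcal A$ replaced by its complement.}
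\medskip

The complement has flux $-\Phi$, so it suffices to treat $\Phi<0$. Fix an integer $N\ge4/\beta$. We first construct smooth functions $I_0$ and $I_1$, with $I_0$ negative inside $\Gamma$, positive outside, and of nonzero gradient on it, such that
\begin{equation}
\D I_0=O(|I_0|^{N+1}),\qquad \D I_1+\tfrac16\Delta u\cdot\nabla I_0=O(|I_0|^N).
\label{normal}
\end{equation}
Only a neighborhood of $\Gamma$ matters. By the Diophantine condition any smooth function $F$ can be written there as $\bar F+\D\vartheta+O(I_0)$, with $\bar F$ constant and $\vartheta$ smooth.

Start from any $I_0$ with the stated signs and gradient. Since $\Gamma$ is invariant, $\D I_0=FI_0^j$ with $j=1$. Whenever such a relation holds, replacing $I_0$ by $I_0\exp(-\vartheta I_0^{j-1})$ turns it into $\D I_0=\bar FI_0^j+O(|I_0|^{j+1})$. If $\bar F$ were not zero, the flow would cross a nearby level surface of $I_0$ everywhere in the same direction, and could not preserve volume. So $\bar F=0$, and induction on $j$ gives the first relation.

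For the second, start from $I_1=0$ and $j=0$, and suppose that its left side is $FI_0^j$ with $j<N$. Subtracting $\vartheta I_0^j$ from $I_1$ turns this into $\bar FI_0^j+O(|I_0|^{j+1})$. Now integrate over the shell $0<I_0<h$. The term with $\Delta u$ gives zero, because $\Delta u$ is solenoidal. The term $\D I_1$ gives a boundary flux, which is $O(h^{N+1})$ by the first relation. The integral of $I_0^j$ is of exact order $h^{j+1}$, so again $\bar F=0$, and Eq.~(\ref{normal}) follows by induction.

Next write $W\cdot\nabla I_0=-\Lambda+\D\vartheta+O(I_0)$ with $\Lambda$ constant. Over the same shell the left side has integral $h\Phi+O(h^2)$, so $\Lambda>0$. We apply (I) to $I=I_0+a^2I_1$. In a layer $|I_0|\le La^\beta$ the first two terms on the right of Eq.~(\ref{law}) add up to $O(a^4)$, by Eq.~(\ref{normal}). For small $\eps$ we have $\eps|S:M|\le\Lambda/4$, and $\D\vartheta$ is absorbed into $\xi$ as before. For small $a$, therefore, during any time interval $[t_1,t_2]$ that the sphere spends in the layer,
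\begin{equation}
I_0\big|_{t_1}^{t_2}\le-\tfrac12\eps\Lambda a^3(t_2-t_1)+Ca^2 .
\label{valve}
\end{equation}
Choose $L$ so that $|I_0|\le La^\beta/3$ within a distance $a^\beta$ of $\Gamma$. A sphere that starts with $I_0\le La^\beta/3$ cannot reach the outer edge of the layer, since $a^2\ll a^\beta$. It attains $I_0\le-La^\beta$ within a time $Ca^{\beta-3}$. Thereafter Eq.~(\ref{valve}) keeps $I_0$ below $-La^\beta+Ca^2<-La^\beta/3$. This proves (III).

For the oscillating cells of Eq.~(\ref{cell}), Eq.~(\ref{Su}) gives
\begin{equation}
\nabla\cdot W=c\,(|u|^2-2\gamma^2),
\label{div}
\end{equation}
and we can find the sign of $\Phi$ for two kinds of island. {\it An island around a vortex center expels the sphere if its boundary stays close enough to a given streamline $|\psi|=h\in(0,1)$.} Indeed the outward flux of $W$ through that streamline is positive by Eq.~(\ref{out}), and $\nabla\cdot W$ is bounded. In contrast, {\it there is a $\delta_0>0$ such that, if $|\mu\omega|\le\delta_0$, every island contained in the layer $|\psi|\le\delta_0$ captures the sphere.} To see this, move with the cells, so that the velocity is the steady one plus $(\mu\omega\cos\omega t,0)$. If the claim failed there would be a sequence of islands with $\Phi\ge0$ and $\delta_0\to0$. Their normalized volumes are invariant measures. Projected on the plane of the cells, they have a weak limit point that is invariant under the steady flow and supported on $\psi=0$. By Poincar\'e recurrence it is carried by the hyperbolic points. There $\nabla\cdot W=-2c$, which contradicts $\Phi\ge0$.

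Standard perturbation theory \cite{kam} shows that both kinds occur for each $\omega>0$ and all small $\mu\ne0$. In the moving frame the Hamiltonian is $\cos x_1\cos x_2+\mu\omega x_2\cos\omega t$. On the unperturbed streamline $\psi=h$ we have $\dot x_2=k\,{\rm cn}(t,k)$ with $k^2=1-h^2$. The period $4K(k)$ has nonzero derivative, so the KAM theorem supplies islands of the first kind. The period also diverges as $h\to0$, so we may choose $h<\delta_0/2$ for which it is an odd multiple of $2\pi/\omega$. No odd harmonic of ${\rm cn}$ vanishes, and hence the average of the perturbation at this resonance is a nonzero cosine. The resonant normal form is a perturbed pendulum, whose Diophantine librations persist by Moser's small-twist theorem and bound islands of the second kind.

We come finally to targeting. Suppose that we are given an arbitrary periodic Hamiltonian $H(t,x_1,x_2)$ and one of its islands, and wish the sphere to be captured there. The component $u_3$ is still at our disposal. It has no effect on the Hamiltonian dynamics, but it does enter the lift.

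\medskip
(IV) {\it For every $H$ and every island $\mathcal A$ there is a smooth $u_3$ for which $\Phi<0$, and another for which $\Phi>0$.}
\medskip

Take $u_3=I_0+\lambda\phi$, with $I_0$ as above, $\lambda$ real, and $\phi(t,x_1,x_2)\in[0,1]$ smooth and zero near $\Gamma$. On $\Gamma$ the strain does not depend on $\lambda$, so by Eq.~(\ref{W}) the flux through $\Gamma$ is an affine function of $\lambda$. Let $\nu$ be the outward normal, in the plane, to the section $\Gamma_t$ of the torus at time $t$. The slope is
\[
\frac{d\Phi}{d\lambda}=\int dt\oint_{\Gamma_t}dl\int\nu_i\mathcal K_{i3}(y)\,\phi(t,x+y)\,dy .
\]
The part of $\nu_i\mathcal K_{i3}$ that comes from the planar strain is odd in $y_3$ and drops out. The strain due to $u_3$ has $n\cdot Sn=|\nabla I_0|\,(n\cdot\nu)\,n_3$, so its part is
\[
\frac5{4\pi}|\nabla I_0|\,\frac{(n\cdot\nu)^2n_3^2}{r^4}+O(r^{-1}).
\]
The spatial gradient $\nabla I_0$ does not vanish on $\Gamma$, since $\D I_0=0$ there. The first term is thus nonnegative and not integrable, while the second is integrable. As $\phi$ increases to one off $\Gamma$, the slope tends to $+\infty$ by monotone convergence. We fix $\phi$ so that the slope is positive, and then $\lambda$ gives $\Phi$ either sign. This proves (IV), and by (III) the chosen island captures, or expels, every sphere that comes within $a^\beta$ of its boundary.

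These results concern a single sphere at a small Reynolds number, whose bound we have not made explicit. They do not contradict the simulations of Ref.~\cite{babiano}, which lie above the threshold of the truncated model. Nor do they assert that a sphere released anywhere in a chaotic sea will reach a given island. They do show that below the threshold a neutrally buoyant sphere still selects among fluid trajectories. Reducing its radius postpones this selection, to times of order $a^{-3}$, but does not prevent it.

\begin{thebibliography}{99}

\bibitem{babiano} A. Babiano, J. H. E. Cartwright, O. Piro, and A. Provenzale, Phys. Rev. Lett. {\bf 84}, 5764 (2000).

\bibitem{weak} D. Serre, Japan J. Appl. Math. {\bf 4}, 99 (1987); M. D. Gunzburger, H.-C. Lee, and G. A. Seregin, J. Math. Fluid Mech. {\bf 2}, 219 (2000).

\bibitem{maxey} M. R. Maxey and J. J. Riley, Phys. Fluids {\bf 26}, 883 (1983).

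\bibitem{sapsis} T. Sapsis and G. Haller, Phys. Fluids {\bf 20}, 017102 (2008).

\bibitem{memory} G. P. Langlois, M. Farazmand, and G. Haller, J. Nonlinear Sci. {\bf 25}, 1225 (2015); P. Kumar, A. V. S. Nath, M. Panchagnula, and A. Roy, Phys. Rev. Fluids {\bf 10}, 104304 (2025).

\bibitem{bailout} J. H. E. Cartwright, M. O. Magnasco, and O. Piro, Phys. Rev. E {\bf 65}, 045203(R) (2002); J. H. E. Cartwright, M. O. Magnasco, O. Piro, and I. Tuval, Phys. Rev. Lett. {\bf 89}, 264501 (2002).

\bibitem{bravin} M. Bravin and \v S. Ne\v casov\'a, {\it On the trajectory of a light small rigid body in an incompressible viscous fluid}, arXiv:2211.15610.

\bibitem{segre} G. Segr\'e and A. Silberberg, Nature {\bf 189}, 209 (1961).

\bibitem{lift} R. G. Cox and H. Brenner, Chem. Eng. Sci. {\bf 23}, 147 (1968); B. P. Ho and L. G. Leal, J. Fluid Mech. {\bf 65}, 365 (1974); J. A. Schonberg and E. J. Hinch, J. Fluid Mech. {\bf 203}, 517 (1989); K. Hood, S. Lee, and M. Roper, J. Fluid Mech. {\bf 765}, 452 (2015).

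\bibitem{fukada} T. Fukada, W. Fornari, L. Brandt, S. Takeuchi, and T. Kajishima, {\it A numerical approach for particle-vortex interactions based on volume-averaged equations}, arXiv:1705.09582.

\bibitem{walls} H. Wu, F. Roman\`o, and H. C. Kuhlmann, J. Fluid Mech. {\bf 906}, A4 (2021); X. Liu, P. K. Das, and S. Hilgenfeldt, J. Fluid Mech. {\bf 1007}, A33 (2025).

\bibitem{galdi} G. P. Galdi, {\it An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed. (Springer, New York, 2011), Sec.~III.3. On a bounded Lipschitz domain the divergence has a bounded linear right inverse from $L^2$ functions of zero mean to $H^1_0$, which takes smooth compactly supported functions to smooth compactly supported fields.

\bibitem{kim} S. Kim and S. J. Karrila, {\it Microhydrodynamics} (Butterworth-Heinemann, Boston, 1991).

\bibitem{kam} C. L. Siegel and J. K. Moser, {\it Lectures on Celestial Mechanics} (Springer, Berlin, 1971), Secs.~32--34; V. I. Arnold, V. V. Kozlov, and A. I. Neishtadt, {\it Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed. (Springer, Berlin, 2006), Chap.~6.

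\end{thebibliography}

\end{document}
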